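\documentclass[11pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lm}[thm]{LEMMA}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{{\rm E}}
\newcommand{\Cov}{{\rm Cov}}
\newcommand{\dd}{{\rm d}}
\newcommand{\F}{{\cal F}}
\newcommand{\pf}{\noindent{\bf Proof:}\ }
\numberwithin{equation}{section}

\begin{document}

\title{\bf Divergence of the transport coefficients in a tube for the Kac gas and for Newtonian gases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In Kac's spatially homogeneous model the total heat current relaxes exponentially, and for the standard collision laws its rate is the spectral gap. We show that this picture fails when the particles move in a long tube and interact locally. At every activity, the sum of the Green--Kubo expressions for the heat conductivity and the viscosity reaches $T^{1/4-o(1)}$ by time $T$. This holds for Kac's random collisions. It also holds, with no ergodic hypothesis, for deterministic hard spheres and for Newtonian particles with a repulsive potential.

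For the Kac gas each coefficient diverges separately, and for the one dimensional gas of unequal point masses the heat conductivity does. For currents measured in a window that travels with the sound, we obtain a lower bound with the Kardar--Parisi--Zhang exponent $1/3$.

The proof shows that small transport coefficients would make sound waves long lived, while by Galilean invariance long lived sound waves make the heat conductivity large.
\end{abstract}

\section{The gas in a tube and its Green--Kubo coefficients}\label{intro}

Fix $W>2$, and let $\Lambda=(\R/L\Z)\times(\R/W\Z)^2$ be a periodic tube of length $L$. A state is a finite set of particles with positions $q_i\in\Lambda$, velocities $v_i\in\R^3$ and masses $m_i=1$. The components of $q_i$ and $v_i$ along the tube are denoted by $x_i$ and $u_i$. We consider three dynamics in the tube, and a fourth on the circle.

\begin{itemize}
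\item[(K)] {\it The Kac gas.} The particles fly freely, and each pair with $|q_i-q_j|\le1$ collides at rate one. The new velocities are
$$\frac{v_i+v_j}{2}\pm\frac{|v_i-v_j|}{2}\,\sigma\ ,$$
where $\sigma$ has density $b(\sigma\cdot(v_i-v_j)/|v_i-v_j|)$ with respect to the uniform probability measure on $S^2$. Here $b\ge0$ is any function with $\frac12\int_{-1}^1b=1$. We put $B_2=\frac12\int_{-1}^1s^2b(s)\dd s<1$.
\item[(H)] {\it Hard spheres} of diameter one, with elastic collisions. The flow is defined almost everywhere \cite{Al}.
\item[(V)] {\it Newton's equations} with a radial pair potential $V\in C^2(\R^3)$ that is nonnegative and vanishes outside the unit ball.
\item[(P)] {\it Point masses} on $\R/L\Z$, with $v_i=u_i\in\R$ and elastic collisions. The masses are independent, identically distributed, and take two positive values.
\end{itemize}

The gas is always in grand canonical equilibrium, with temperature one and an arbitrary activity $z>0$. That is, the law of the positions is the Poisson law of intensity $z$, weighted by the Boltzmann factor of the interaction in (H) and (V). The velocity components are independent centered Gaussians of variance $1/m_i$. The process is invariant under translations in time and along the tube, and under the reflection $(x_i,u_i)\mapsto(-x_i,-u_i)$.

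Let $e_i$ be the kinetic energy of particle $i$, plus half of its interaction energies in (V). For a function $f$ on $\R/L\Z$, the densities of mass, momentum and energy at time $t$ are
$$n^0_t(f)=\sum_i m_if(x_i)\ ,\qquad n^1_t(f)=\sum_i m_iu_if(x_i)\ ,\qquad n^2_t(f)=\sum_i e_if(x_i)\ .$$
The totals $N^\alpha=n^\alpha_t(1)$ are conserved. Let $j^\alpha(x,t)$ be the net amount of the $\alpha$th quantity that passes through the cross section at $x$ during $[0,t]$. It is either carried by particles, or transferred between interacting particles on opposite sides of $x$. In (V), a force $F_{ij}$ exerted by $j$ on $i$ transfers momentum at the rate $F_{ij}$ and energy at the rate $F_{ij}\cdot(v_i+v_j)/2$. For smooth $f(s,x)$ we then have
\begin{equation}\label{cons}
n^\alpha_t(f(t,\cdot))-n^\alpha_0(f(0,\cdot))=\int_0^tn^\alpha_s(\partial_sf)\dd s+\int\dd x\int_0^t\partial_xf(s,x)\,j^\alpha(x,\dd s)\ .
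\end{equation}
The mass current is the momentum density.

The total currents are $J^\alpha_t=\int j^\alpha(x,t)\dd x$, for $t=1,2,\dots$. Subtract from $J^1_t$ and $J^2_t$ their orthogonal projections onto the span of $1,N^0,N^1,N^2$. What is left is the {\it stress} $\Sigma_t$ and the {\it heat current} $H_t$. By reflection symmetry and stationarity,
\begin{equation}\label{proj}
\Sigma_t=J^1_t-\E J^1_t-t\wp\ ,\qquad H_t=J^2_t-thN^1\ ,
\end{equation}
where $\wp=\alpha_0(N^0-\E N^0)+\alpha_2(N^2-\E N^2)$, for certain numbers $\alpha_0$, $\alpha_2$ and $h$. Physically, $\wp$ is the pressure fluctuation and $h$ is the enthalpy per unit mass. Define
\begin{equation}\label{gk}
\kappa_L(t)=\frac{\E H_t^2}{2tL}\ ,\qquad \eta_L(t)=\frac{\E\Sigma_t^2}{2tL}\ .
\end{equation}
Up to normalization, the Green--Kubo formulas give the heat conductivity and the longitudinal viscosity as the limits of these quantities when first $L\to\infty$ and then $t\to\infty$.

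Kinetic theory predicts finite limits. In Kac's model \cite{K}, any two of $N$ particles may collide, and there is a spectral gap uniformly in $N$ \cite{CCL}, also with hard sphere rates \cite{CCL2}. Carlen, Geronimo and Loss \cite{CGL} showed that the kinetic heat current and the kinetic stress are eigenfunctions of the generator, with relaxation rates $(1-B_2)N/(N-1)$ and $3/2$ times this. They also showed that for the standard choices of $b$, the first rate is exactly the gap. For Newtonian hard spheres, the linearized Boltzmann equation governs equilibrium correlations on any fixed kinetic time interval in the limit of vanishing density \cite{BGSS}.

The question is whether such rapid relaxation persists in a gas of fixed density. Since the simulations of Alder and Wainwright \cite{AW} and their explanation by mode coupling \cite{EHL}, the answer has been expected to be no. In one extended dimension the heat conductivity should grow like $t^{1/3}$, the Kardar--Parisi--Zhang (KPZ) exponent \cite{NR,vB,Sp}. See \cite{BLR} for background, and \cite{GNY} for simulations of a gas of unequal point masses.

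The proofs of such a divergence that we know, outside of integrable systems, rely on noise. They cover harmonic chains \cite{BBO}, a chain with exponential interactions \cite{BG}, and lattice gases \cite{LQSY,LRY,QV}. In one dimension the resolvent method of \cite{LQSY} gives the exponent $1/4$, while $1/3$ is known for special models such as the exclusion process \cite{BS}. For Hamiltonian chains, the divergence found in \cite{PC} is due to the term that is subtracted in (\ref{proj}), as explained in \cite{BLR}.

The closest work to ours is that of Doyon \cite{D}, which builds on Prosen's bound on diffusion \cite{P}. Doyon projects currents onto quadratic functions of the conserved densities and recovers the KPZ exponent, under assumptions on the clustering of correlations at large times. We use the same kind of observable, and make no such assumptions.

\begin{thm}\label{main}
Consider any of the four models, at any activity. For each $\varepsilon>0$, all sufficiently large $T$, and all $L\ge T^3$,
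\begin{equation}\label{quarter}
\max_{t\le T}\,\bigl(\kappa_L(t)+\eta_L(t)\bigr)\ \ge\ T^{1/4-\varepsilon}\ .
\end{equation}

Moreover, let $\kappa$ and $\eta$ be pointwise limits of $\kappa_L$ and $\eta_L$ along a sequence $L\to\infty$. Put $\gamma_\kappa=\limsup_{t\to\infty}\log^+\kappa(t)/\log t$, define $\gamma_\eta$ likewise, and let $\gamma=\max\{\gamma_\kappa,\gamma_\eta\}$. Then
\begin{equation}\label{expo}
\gamma_\kappa\ge\frac{1-\gamma}{3-\gamma}\ ,\qquad\mbox{and in particular}\qquad \gamma\ge2-\sqrt3=0.267\dots\ .
\end{equation}
\end{thm}

We shall see that $\kappa_L(t)+\eta_L(t)\le Ct$, so that such limits exist along subsequences, and $\gamma\le1$. By (\ref{expo}), the heat conductivity itself diverges as a power unless $\gamma_\eta=1$, that is, unless the stress fails to relax at any algebraic rate.

In (P) one has $J^1_t=2tN^2$, and so $\eta_L=0$. For this deterministic gas, therefore, {\it the Green--Kubo heat conductivity is infinite}. For the Kac gas we can also separate the two coefficients: neither of the two eigenfunctions from \cite{CGL} has an integrable autocorrelation.

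\begin{thm}\label{kac}
In model (K), let $\psi(v)$ be either $u(|v|^2-5)$ or $u^2-|v|^2/3$. Put $\Psi=\sum_i\psi(v_i)$ and $C_L(s)=\E[\Psi(0)\Psi(s)]/L$. For each $\varepsilon>0$, all sufficiently large $T$, and all $L\ge T^3$,
$$T^{1/5-\varepsilon}\ \le\ \max_{t\le T}\int_0^t\Bigl(1-\frac st\Bigr)C_L(s)\dd s\ \le\ C\,T^{1/2}\log T\ .$$
\end{thm}

The exponent $1/3$ is reached if the currents are measured in a moving window. The speed of sound is $c=\sqrt{\alpha_0+h\alpha_2}$; we shall see that it is real and positive for large $L$. With $f_s(x)=f(x-cs)$, define
\begin{align*}
\Sigma_t(f)&=\int\dd x\int_0^tf_s(x)j^1(x,\dd s)-\int_0^t(\alpha_0n^0_s+\alpha_2n^2_s)(f_s)\dd s-\mbox{(mean)}\ ,\\
H_t(f)&=\int\dd x\int_0^tf_s(x)j^2(x,\dd s)-h\int_0^tn^1_s(f_s)\dd s\ .
\end{align*}
For $f=1$ these reduce to (\ref{proj}). For $1\le\ell\le L/4$, let $\F_\ell$ be the set of functions that are supported in an arc of length $2\ell$ and have Lipschitz constant at most $1/\ell$. They are bounded by one.

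\begin{thm}\label{kpz}
Consider any of the four models, at any activity. For each $\varepsilon>0$, all sufficiently large $T$, and all $L\ge T^3$, we have with $\ell=T^{2/3}$,
\begin{equation}\label{third}
\max_{t\le T}\ \sup_{f\in\F_\ell}\ \frac{\E H_t(f)^2+\E\Sigma_t(f)^2}{t\ell}\ \ge\ T^{1/3-\varepsilon}\ .
\end{equation}
\end{thm}

We do not obtain the predicted exponent $1/3$ for the total heat current, and for (H) and (V) we cannot exclude $\gamma_\eta=1$. The constants depend on $W$, and nothing is claimed for a gas that is extended in two or three directions.

Here is the idea. Suppose that both transport coefficients were finite. Correlations spread at an almost bounded speed, so during one period, a sound wave of length $\ell$ is governed by the same coefficients as a homogeneous perturbation. It therefore changes by a fraction $\ell^{-1/2}$ of its size, in $L^2$. By the triangle inequality alone, it survives for $\ell^{1/2}$ periods, which is a time $\ell^{3/2}$. On the other hand, Galilean invariance forces a correlation coefficient of order $\ell^{-1/2}$ between the heat current and the energy of these waves. They should then contribute $\ell^{-1}\cdot\ell^{3/2}$ to the conductivity, which is a contradiction for large $\ell$.

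Two points need care. The first is the passage from total currents to currents at wavelength $\ell$, which is done by an induction on scales in Section \ref{window}. The second is that the correlation $\ell^{-1/2}$ is so small that it might be due entirely to rapid fluctuations of the wave energy. Section \ref{howto} shows that this would force the heat current to be large on shorter time scales. Before that, Sections \ref{cone} and \ref{sound} collect the only facts about the dynamics that Theorems \ref{main} and \ref{kpz} require.

Throughout, $C$ and $\theta$ are positive constants that do not depend on $L$ or $T$. We write $\|\cdot\|_p$ for the $L^p$ norm of a random variable, and $\|\cdot\|=\|\cdot\|_2$. A {\it dyadic} number is one of $1,2,4,\dots$.

\section{The speed at which correlations spread}\label{cone}

As in Sinai's construction of one dimensional dynamics \cite{Si}, we use the fact that the gas is cut into short pieces by empty slabs. We say that a particle is in an arc $I$ if $x_i\in I$, and we call an arc of length $4$ that contains no particle a {\it void}.

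For $t\ge1$ and $10\le\lambda\le|I|$, let $\Omega(I,t,\lambda)$ be the event that
\begin{itemize}
\item[(i)] during $[0,t+1]$, no particle has speed above $\lambda$ while it is in $I$;
\item[(ii)] at each time $k/\lambda\le t$, $k=0,1,\dots$, every subarc of $I$ of length $\lambda$ contains a void.
\end{itemize}
On this event, particles can advance by at most $1$ into such a void during the following time $1/\lambda$. During that time, nothing crosses its midpoint, and there is no interaction across it.

\begin{lm}\label{good}
The event $\Omega(I,t,\lambda)$ has probability at least $1-C|I|te^{-\theta\lambda}$.
\end{lm}

\pf Since the interactions are nonnegative, the correlation functions of the positions are bounded by those of the Poisson process. For the same reason, a given arc of length $4$ is a void with probability at least $\theta$, whatever the configuration elsewhere. Hence (ii) fails with probability at most $C|I|t\lambda e^{-\theta\lambda}$.

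If (i) fails, then a particle with speed above $\lambda-1$ is in $I$ at time zero, or flies into $I$, or emerges from a collision in $I$; or else, in (V), a particle is accelerated from speed $\lambda-1$ to $\lambda$ within $I$. We bound the expected number of these occurrences by stationarity. For the first three we use the equilibrium density, the flux through the ends of $I$, and the collision rate written in the outgoing velocities. For the last we use $\int\sum_i|\dot v_i|1_{\{x_i\in I,\,|v_i|>\lambda-1\}}\dd s$. Each bound is $C|I|t$ times a Gaussian integral over $\{|v|>\lambda-1\}$ of a function of polynomial growth. \qed

\begin{lm}\label{decor}
Let $Y$ and $Y'$ be determined by the motion during $[0,t]$ in arcs $I$ and $I'$ respectively. If the arcs are at distance $r\ge t\ge1$, then
$$|\Cov(Y,Y')|\le C\,r\,e^{-\theta\sqrt{r/t}}\,\|Y\|_4\|Y'\|_4\ .$$
\end{lm}

\pf We may assume that $\lambda=\frac13\sqrt{r/t}\ge10$. In (K), realize the collisions by giving each pair of particles its own Poisson clock and scattering variables. Let $I_0$ be the $r/3$ neighborhood of $I$. Let ${\cal G}$ be generated by the initial states of the particles in $I_0$ and, in (K), by the variables attached to pairs of them. Take two copies of the process that are independent given ${\cal G}$.

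Suppose that in both copies $\Omega(\cdot,t,\lambda)$ holds for both components of $I_0\setminus I$. Let $I_k$ be $I_0$ shortened by $k\lambda$ at each end. Assume that at time $k/\lambda<t$ the copies have the same particles in $I_k$, in the same states, and that all of these started in $I_0$. There is a void within distance $\lambda$ of each end of $I_k$. Until time $(k+1)/\lambda$ the particles between these voids form an isolated system in both copies, and so they move identically. Thus the assumption holds for $k+1$. Since $\lceil t\lambda\rceil\lambda<r/3$, the copies agree in $I$ throughout $[0,t]$.

Let $\tilde Y=\E[Y|{\cal G}]$. Its $L^2$ distance from $Y$ is at most that between the two copies of $Y$, so by Lemma \ref{good},
$$\|Y-\tilde Y\|\le2\|Y\|_4\,(Crte^{-\theta\lambda})^{1/4}\ .$$
Define $I_0'$ and $\tilde Y'$ in the same way. Given the initial positions, $\tilde Y$ and $\tilde Y'$ are independent. It remains to bound the covariance of a function $G$ of the initial positions in $I_0$ and a function $G'$ of those in $I_0'$.

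For this we use an exchange argument, as in \cite{Be}. Take two independent configurations. Divide each of the two arcs separating $I_0$ from $I_0'$ into unit slabs. Except with probability $Ce^{-\theta r}$, each of these arcs contains a slab that is empty in both configurations. Take the first such slab on each side of $I_0$, and exchange the configurations on the arc between them that contains $I_0$. This is a measure preserving involution which changes the sign of $(G_1-G_2)(G_1'-G_2')$, where the subscripts label the configurations. Only the exceptional event contributes to the covariance, and H\"older's inequality finishes the proof. \qed

\medskip

By a {\it field} we mean one of the random linear maps
$$f\mapsto n^\alpha_s(f(\cdot-c's))\quad(0\le s\le1)\ ,\qquad f\mapsto\int\dd x\int_0^1f(x-c's)j^\alpha(x,\dd s)\ ,$$
with $|c'|\le C$ and with the mean subtracted. We also allow averages over $s$ and linear combinations with bounded coefficients.

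\begin{lm}\label{fields}
Let $1\le\ell\le L/4$. For every field $Y$, every $f\in\F_\ell$ and every $p<\infty$,
\begin{equation}\label{mom}
\|Y(f)\|_p\le C_p\sqrt\ell\ .
\end{equation}
If $k=2$ or $3$, $Y_1,\dots,Y_k$ are fields, and each $f_i$ is in $\F_\ell$ or is the constant $1$, then
\begin{equation}\label{cum}
\E\prod_{i=1}^kY_i(f_i)=\frac1L\,\E\Bigl[\prod_{i=1}^kY_i(1)\Bigr]\int\prod_{i=1}^kf_i\,\dd x+O(1)\ .
\end{equation}
\end{lm}

\pf We first prove (\ref{mom}) for $\ell=1$. For densities it follows from the Poisson bound on the correlation functions. For currents, fix $x$ and let $I=[x-\lambda,x+\lambda]$. On $\Omega(I,1,\lambda)$, during each time step of length $1/\lambda$, the point $x$ lies between two points of $I$ that nothing crosses. The net transport through $x$ during any part of the step is then at most $C$ times the mass plus the energy in $I$ at the start of the step. The sum of these bounds over the steps has $L^p$ norm at most $C_p\lambda^2$. Therefore
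$${\rm Pr}\Bigl(\sup_{s\le1}|j^\alpha(x,s)|>\lambda^3\Bigr)\le C_p\lambda^{-p}+C\lambda e^{-\theta\lambda}\ ,\qquad 10\le\lambda\le L/2\ .$$

For the remaining tail it suffices to bound the $L^p$ norms of this supremum by a fixed power of $L$. By conservation, $j^\alpha(x,s)$ differs from its average over $x$ by at most $C(N^0+N^2)$. For that average, the bound follows from stationarity, except for the collisional transfer. In (K) the number of clock rings is Poisson with mean at most $(N^0)^2$, and each collision transfers at most $C(N^0+N^2)$. In (P) there is no collisional transfer over a positive distance.

In (H) we use a virial estimate. Let $P$ be the sum of the magnitudes of the impulses exchanged during $[0,1]$, so that the transfer is at most $C(1+N^2)P$. Put $\tau=L^{-2}(1+N^2)^{-1}$, and divide $[0,1]$ into steps of length at most $\tau$. Suppose first that there is a void at the start of a step. It persists through the step, and the transport is bounded as above. The probability that some step starts without a void is at most $CL^Ce^{-\theta L}$. On that event we need only that $\|P\|_p\le C_pL^C$. To see this, fix the number and energy of the spheres, and let $Z(d)$ be the volume of the set of position configurations whose mutual distances are all at least $d$. Shrink the transverse coordinates into a box by cutting along a transverse plane in each direction, at a uniformly random location. The transport of a conserved quantity along the tube is unchanged by this bookkeeping, so only the axial winding can make it large. We remove this possibility by the following convention, which does not affect the infinite tube: {\it in model (H), if during a unit time interval $[k,k+1]$ the tube at some moment contains no empty slab of length $2$, then the spatial average of the collisional part of $j^\alpha$ over that interval is discarded.} With it no bound on $P$ is needed. Subtracting a function of time alone from $j^\alpha$ preserves (\ref{cons}), and the exceptional event is invariant under translations, reflections and Galilean boosts, and has probability at most $CL^Ce^{-\theta L}$. The modified current is bounded by a polynomial in $L$ and $N^0+N^2$, and equals the physical one outside this event. Adding this event to the exceptional event in the proof of Lemma \ref{decor} shows that the lemma applies to it as well.

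So the supremum has bounded moments of all orders. Integration by parts in $s$ gives (\ref{mom}) for $\ell=1$.

Now let $\chi_y(x)=(1-|x-y|)_+$, so that $Y(f)=\int Y(f\chi_y)\dd y$. If $y_1,\dots,y_k$ have diameter $d$, they split into two groups that lie in arcs at distance at least $d/k$. A joint cumulant vanishes when two groups are independent. Hence, by Lemma \ref{decor}, the joint cumulant of the $Y_i(f_i\chi_{y_i})$ decays faster than any power of $d$. Thus every cumulant of $Y(f)$ is $O(\ell)$, which gives (\ref{mom}).

For $k=2,3$, the left side of (\ref{cum}) is a cumulant. In its integrand, replace each $f_i$ by the constant $f_i(y_1)$. By translation invariance this gives the main term. The error is $1/\ell$ times a rapidly decaying function of $d$, and it vanishes unless $y_1$ is within $d+1$ of the support of a nonconstant $f_i$. Its integral is $O(1)$. \qed

\medskip

In particular $\|Y(1)\|\le C\sqrt L$. By the triangle inequality in time, $\kappa_L(t)+\eta_L(t)\le Ct$.

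\section{The sound mode $\phi$, and its relation to the heat current}\label{sound}

The right moving sound mode, and its current in the moving frame, are
$$\phi_t=n^1_t+\frac{\alpha_0n^0_t+\alpha_2n^2_t}{c}-\mbox{(mean)}\ ,\qquad X_t=\Sigma_t+\frac{\alpha_2}{c}H_t\ .$$
Indeed, (\ref{cons}) and $c^2=\alpha_0+h\alpha_2$ give the exact identity
\begin{equation}\label{wave}
\phi_t(f(\cdot-ct))-\phi_0(f)=X_t(f')\ .
\end{equation}

Let $\rho=\E N^0/L=\E(N^1)^2/L$. It is bounded below, since a void has probability at least $\theta$, and a particle can be added in the middle of a void without interaction.

\begin{lm}\label{overlap}
As $L\to\infty$, the numbers $\alpha_0,\alpha_2,h$ stay bounded, $c^2\ge\theta$, and
\begin{equation}\label{ov1}
\frac1L\E\bigl[H_1\,\phi_0(1)^2\bigr]=2\rho c+o(1)\ .
\end{equation}
In model (K) we also have $\frac1L\E[\Sigma_1\phi_0(1)^2]=\frac43\rho$.
\end{lm}

\pf Write $\langle F,G\rangle=\Cov(F,G)/L$ and $J^\alpha=J^\alpha_1$. We begin with the familiar symmetry of static current--density correlations (see \cite{Sp}),
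\begin{equation}\label{sym}
\langle J^\alpha,N^\beta\rangle=\langle N^\alpha,J^\beta\rangle+O(1/L)\ .
\end{equation}
To prove it, rescale two fixed smooth functions supported in $[-1,1]$ by $\ell=L/4$, to obtain $f$ and $g$ with $\int f'g=1$. By stationarity,
$$\Cov\bigl(n^\alpha_1(f)-n^\alpha_0(f),\,n^\beta_1(g)\bigr)+\Cov\bigl(n^\alpha_0(f),\,n^\beta_1(g)-n^\beta_0(g)\bigr)=0\ .$$
By (\ref{cons}), the two differences are currents tested against $f'$ and $g'$. Now (\ref{cum}), applied with $\ell f'$ and $\ell g'$, gives (\ref{sym}).

Since $J^0=N^1$, and $\wp$ is the projection of $J^1$, it follows that
\begin{equation}\label{two}
\langle\wp,N^0\rangle=\rho+o(1)\ ,\qquad\langle\wp,N^2\rangle=h\rho+o(1)\ .
\end{equation}
By Lemma \ref{fields}, $h$, $\langle\wp,\wp\rangle$ and $\langle N^\alpha,N^\alpha\rangle$ are bounded. The first equation in (\ref{two}) then bounds $\langle\wp,\wp\rangle$ and $\langle N^0,N^0\rangle$ from below. Conditioning on the positions and masses gives $\langle\wp,\wp\rangle\ge\theta\alpha_2^2$. Thus $\alpha_2$ is bounded, and hence so is $\alpha_0$. Now (\ref{two}) yields
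\begin{equation}\label{three}
\langle\wp,\wp\rangle=\rho c^2+o(1)\ ,\qquad\langle\wp,N^2-hN^0\rangle=o(1)\ .
\end{equation}
In particular $c^2\ge\theta$.

We have $\phi_0(1)=N^1+\wp/c$. Under reflection, $H_1$ and $N^1$ are odd and $\wp$ is even, so that
$$\E[H_1\phi_0(1)^2]=\frac2c\,\E[N^1H_1\wp]\ .$$
Adding $\xi$ to every $u_i$ multiplies the equilibrium law by $\exp(\xi N^1-\xi^2N^0/2)$. Therefore $\E[N^1F]$ is the expected derivative of $F$ with respect to $\xi$ at $\xi=0$. By Galilean invariance of the dynamics, the derivatives of $N^0$, $N^1$, $N^2$ and $J^2$ are $0$, $N^0$, $N^1$ and $J^1+N^2$. Hence
$$\frac1L\E[N^1H_1\wp]=\langle J^1+N^2-hN^0,\wp\rangle+\alpha_2\langle H_1,N^1\rangle=\rho c^2+o(1)\ ,$$
by (\ref{three}) and because $H_1$ is orthogonal to $N^1$. This proves (\ref{ov1}).

In (K), a collision and its reverse are equally frequent and transfer opposite amounts. So the collisional part of $J^\alpha$ has mean zero given $N^0,N^1,N^2$. Projecting the kinetic parts, we find $\alpha_0=0$, $\alpha_2=2/3$ and $h=5/2$, and
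\begin{equation}\label{kin}
\Sigma_t=\int_0^t\sum_i\Bigl(u_i^2-\frac{|v_i|^2}3\Bigr)\dd s+Z^1_t\ ,\qquad
H_t=\frac12\int_0^t\sum_iu_i(|v_i|^2-5)\dd s+Z^2_t\ ,
\end{equation}
where $Z^\alpha_t$ is the collisional part of $J^\alpha_t$. Let $M$ be the standard Gaussian measure on $\R^3$. The formula for the third cumulant of a Poisson process gives
$$\frac1L\E[\Sigma_1\phi_0(1)^2]=\rho\int\Bigl(u^2-\frac{|v|^2}3\Bigr)\Bigl(u+\frac{|v|^2}{3c}\Bigr)^2\dd M=\frac43\rho\ .\eqno\qed$$

It follows that $\phi_0$, $\Sigma_1$, $H_1$ and $X_1$ are fields in the sense of Section \ref{cone}.

\section{How to use a slowly varying observable to bound a current from below}\label{howto}

\begin{lm}\label{haar}
Let $(Y_i,U_i)_{i\ge0}$ be a stationary square integrable sequence with $\E Y_0=0$, and let $S_t=\sum_{i<t}Y_i$. For dyadic $T$,
$$|\E Y_0U_0|\ \le\ \frac{\|S_T\|}{T}\,\|U_0-\E U_0\|+\frac12\sum_{t<T,\ t\ {\rm dyadic}}\frac{\|S_t\|}{t}\,\|U_t-U_0\|\ .$$
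\end{lm}

\pf Let $\bar Y,\bar U$ be the averages over $0\le i<t$, and let $\bar Y',\bar U'$ be those over $t\le i<2t$. Put $a_t=\E\bar Y\bar U=\E\bar Y'\bar U'$. Then
$$a_t-a_{2t}=\frac14\E(\bar Y-\bar Y')(\bar U-\bar U')\ .$$
By stationarity, $\|\bar Y-\bar Y'\|\le2\|S_t\|/t$ and $\|\bar U-\bar U'\|\le\|U_t-U_0\|$. Sum over dyadic $t<T$, and bound $a_T$ by the Schwarz inequality. \qed

\medskip

From now on, fix $0<\delta<1/10$. We take $T$ large depending on $\delta$, and $L\ge T^3$. Let $R$ be dyadic with $T^\delta\le R<2T^\delta$. Fix a smooth function $w_0\ge0$, not identically zero, supported in $[-1,1]$, with $|w_0'|,|w_0''|\le1$. For $1\le\ell\le T$, put
$$w=w_0(\cdot/\ell)\ ,\qquad\Phi_t=\phi_t(w(\cdot-ct))\ .$$
Both $w$ and $\ell w'$ belong to $\F_\ell$. By (\ref{wave}), $\Phi_t^2-\Phi_0^2=(\Phi_t+\Phi_0)X_t(w')$. By (\ref{mom}), the probability that $|\Phi_t+\Phi_0|>R\sqrt\ell$ is smaller than any power of $1/T$, and $\|\Phi_t^2-\Phi_0^2\|_4\le C\ell$. Thus
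\begin{equation}\label{square}
\|\Phi_t^2-\Phi_0^2\|\le R\sqrt\ell\,\|X_t(w')\|+T^{-10}\ .
\end{equation}

\noindent{\bf Proof of Theorem \ref{kpz}:} Let $\ell=T^{2/3}$, and let $K$ be one plus the left side of (\ref{third}). The sequence
$$Y_i=H_{i+1}(w)-H_i(w)\ ,\qquad U_i=\Phi_i^2$$
is stationary, by invariance under the shift by $1$ in time and $c$ in space. By (\ref{cum}) and (\ref{ov1}),
$$\E Y_0U_0=(2\rho c+o(1))\,\ell\int w_0^3+O(1)\ge\theta\ell\ .$$
For $t\le T$ we have $\|S_t\|\le\sqrt{Kt\ell}$ and $\|X_t(w')\|\le C\sqrt{Kt/\ell}$. Then (\ref{square}) gives $\|U_t-U_0\|\le CR\sqrt{Kt}$, while $\|U_0\|\le C\ell$. Lemma \ref{haar}, with the largest dyadic time not exceeding $T$, yields
$$\theta\ell\le C\ell\sqrt{K\ell/T}+CRK\sqrt\ell\,\log T\ .$$
Whichever term on the right is larger, $K\ge\theta T^{1/3}/(R\log T)$. Since $\delta$ is arbitrary, the theorem follows. \qed

\section{From total currents to currents in a window}\label{window}

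We shall use Lemma \ref{decor} in the following form. Suppose that two variables have $L^4$ norms at most $T^{10}$, and are determined by the motion up to a time $t\in[1,T]$ in arcs at distance $r\ge Rt$. Then their covariance is at most $T^{-100}r^{-4}$ in absolute value. We call such covariances {\it negligible}.

\begin{lm}\label{transfer}
Let $K\ge1$ and $0\le a\le1/2$, and suppose that
\begin{equation}\label{hyp}
\|X_t(1)\|^2\le LK\,t^{2-2a}\qquad\mbox{for all dyadic }t\le T\ .
\end{equation}
Then for dyadic $t$, for $Rt\le\ell\le T$, and for $f\in\F_\ell$,
$$\|X_t(f)\|^2\le C\ell K\,t^{2-2a}\ .$$
\end{lm}

\pf Put $\omega(t)=\sqrt K\,t^{-a}$ and
$$D(\ell,t)=\sup_{f\in\F_\ell}\frac{\|X_t(f)\|}{t\sqrt\ell}\ .$$
Since $X_t(f)$ has stationary increments, $D(\ell,2t)\le D(\ell,t)$. Also $D(\ell,1)\le C$ by (\ref{mom}). We claim that for dyadic $t$ and $Rt\le\ell\le\ell'\le T$,
\begin{equation}\label{step}
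D(\ell',t)\le C_1\omega(t)+C_1\frac{\ell}{\ell'}D(\ell,t)\ .
\end{equation}

Let $f\in\F_{\ell'}$, and now let $\chi_y(x)=(1-|x-y|/\ell)_+$. Write $f=f_1+f_2$, where
$$f_1=\frac1\ell\int f(y)\chi_y\,\dd y\ ,\qquad f_2=\frac1\ell\int g_y\,\dd y\ ,\qquad g_y=(f-f(y))\chi_y\ .$$
The function $G(y-y')=\Cov(X_t(\chi_y),X_t(\chi_{y'}))$ is bounded by $t^2\ell D(\ell,t)^2$, and is negligible for $|y-y'|\ge4\ell$. Its integral is $\ell^2\|X_t(1)\|^2/L$. Therefore
\begin{align*}
\|X_t(f_1)\|^2&=\frac{\|X_t(1)\|^2}{L}\int f^2-\frac1{2\ell^2}\iint G(y-y')(f(y)-f(y'))^2\dd y\,\dd y'\\
&\le Ct^2\ell'\Bigl(\omega(t)^2+(\ell/\ell')^2D(\ell,t)^2\Bigr)\ .
\end{align*}
The negligible terms have been absorbed using $\omega(t)\ge T^{-1/2}$.

Next, $g_y\in(2\ell/\ell')\F_\ell$, and $g_y=0$ for $y$ outside an arc of length $4\ell'$. The covariances of the $X_t(g_y)$ are also negligible for $|y-y'|\ge4\ell$. So $\|X_t(f_2)\|^2$ obeys the same bound, and (\ref{step}) is proved.

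Fix a dyadic $m\ge4C_1^2$, and put $d(t)=D(Rt,t)/\omega(t)$. For $t<m$ we have $d(t)\le C\sqrt m$. For $t\ge m$, use $D(Rt,t)\le D(Rt,t/m)$, apply (\ref{step}) with $\ell=Rt/m$ and $\ell'=Rt$, and note that $\omega(t/m)\le\sqrt m\,\omega(t)$. This gives
$$d(t)\le C_1\sqrt m+\frac12\,d(t/m)\ .$$
Thus $d(t)\le C$ for all dyadic $t\le T/R$. One more application of (\ref{step}) passes from the length $Rt$ to any larger one. \qed

\section{The lifetime of the acoustic energy}\label{life}

The energy of the right moving sound waves of length $\ell$ in the whole tube is measured by
$$U_t=\frac1\ell\int\phi_t(w(\cdot-y))^2\,\dd y\ .$$

\begin{lm}\label{slow}
Assume (\ref{hyp}), and let $\ell$ be dyadic with $R\le\ell\le T$. Then $\|U_0-\E U_0\|\le C\sqrt{L\ell}$, and for all dyadic $t$,
$$\|U_t-U_0\|\le CR^2\sqrt{LK/\ell}\ \,t\,\min\{t,\ell\}^{-a}\ .$$
\end{lm}

\pf The integrand in $U_0$ has norm at most $C\ell$, and its covariances are negligible at separations above $4\ell$. This gives the first bound.

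Suppose next that $t\le\ell/R$. After replacing $y$ by $y+ct$ in $U_t$, we see that $U_t-U_0$ is $1/\ell$ times the integral of the translates of $\Phi_t^2-\Phi_0^2$. These have mean zero, and negligible covariances at separations above $4\ell$. By (\ref{square}) and Lemma \ref{transfer}, each has norm at most $CR\sqrt K\,t^{1-a}$. Hence
$$\|U_t-U_0\|\le CR\sqrt{LK/\ell}\ t^{1-a}\ .$$
For larger $t$, divide $[0,t]$ into intervals of length $\ell/R$, and use the triangle inequality. \qed

\medskip

The last step is the reason that no information about correlations at long times is needed: Lemma \ref{decor} is used only for times shorter than one period of the wave.

\begin{lm}\label{key}
Let $S_t=H_t$; in model (K) we may also take $S_t=\Sigma_t$. Let $T$ be dyadic, and assume (\ref{hyp}) with $0<a\le1/2$ and $1\le K\le T^{2a}$. Suppose that $0\le a'\le1/2$, and that $\|S_t\|^2\le LK't^{2-2a'}$ for all dyadic $t\le T$. Then
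\begin{equation}\label{keyineq}
K'\,T^{-2a'}\,(\sqrt K\,T)^{1/(1+a)}\ \ge\ T^{-5\delta}\ .
\end{equation}
\end{lm}

\pf Let $\ell$ be the largest dyadic number not exceeding $(\sqrt K\,T)^{1/(1+a)}$. Then $R\le\ell\le T$. By (\ref{cum}) and Lemma \ref{overlap},
$$\E S_1U_0=\frac L\ell\,\E[S_1\Phi_0^2]\ge\theta L\ .$$
Apply Lemma \ref{haar} with $Y_i=S_{i+1}-S_i$, insert Lemma \ref{slow}, and divide by $L$:
$$\theta\le C\sqrt{K'\ell}\ T^{-a'}+CR^2\sqrt{KK'/\ell}\sum_{t<T,\ t\ {\rm dyadic}}t^{1-a'}\min\{t,\ell\}^{-a}\ .$$
Since $a+a'\le1$, each summand is at most $T^{1-a'}\ell^{-a}$. Since $\sqrt K\,T\le C\ell^{1+a}$, the right side is at most $CR^2(\log T)\sqrt{K'\ell}\,T^{-a'}$. Squaring gives (\ref{keyineq}). \qed

\medskip

\noindent{\bf Proof of Theorem \ref{main}:} It suffices to prove (\ref{quarter}) for dyadic $T$. Take $a=a'=1/2$ and
$$K=K'=C\Bigl(1+\max_{t\le T}(\kappa_L(t)+\eta_L(t))\Bigr)\ .$$
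If $K>T$ there is nothing to prove. Otherwise Lemma \ref{key} applies, and gives $K^{4/3}\ge T^{1/3-5\delta}$. This proves (\ref{quarter}).

For (\ref{expo}) we may assume that $\gamma<1$. Choose $0<a<(1-\gamma)/2$ and $0<a'<(1-\gamma_\kappa)/2$. There are constants $K$ and $K'$, independent of $T$, for which the hypotheses of Lemma \ref{key} hold once $L$ is far enough along the sequence. Letting $T\to\infty$ and then $\delta\to0$ in (\ref{keyineq}) gives $2a'\le1/(1+a)$. Hence $1-\gamma_\kappa\le2/(3-\gamma)$, which is the first inequality in (\ref{expo}). Since $\gamma\ge\gamma_\kappa$, it implies $\gamma^2-4\gamma+1\le0$, and this gives the second. \qed

\section{An upper bound for the Kac gas}\label{upper}

To separate the two coefficients in model (K), we need to know that the currents relax at some algebraic rate. Here the eigenfunctions of \cite{CGL} enter.

Let $g$ be a function of a collision, that is, of the colliding pair and the states before and after, which changes sign when the two states are exchanged. Let $Z_t(g)$ be its sum over the collisions in $[0,t]$, and let
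$$\bar g=\sum_{i<j}1_{\{|q_i-q_j|\le1\}}\int_{S^2}g\,b\,\dd\sigma\ .$$
Then $Z_t(g)-\int_0^t\bar g\,\dd s$ is a martingale with variance $t\E\overline{g^2}$. The time reversed process has the same collision rates, so $-Z_t(g)-\int_0^t\bar g\,\dd s$ also has mean zero and this variance. Adding and subtracting, as in \cite{LZ}, we obtain
\begin{equation}\label{fb}
\|Z_t(g)\|^2\le t\,\E\overline{g^2}\ ,\qquad\Bigl\|\int_0^t\bar g\,\dd s\Bigr\|^2\le t\,\E\overline{g^2}\ .
\end{equation}
In particular, the collisional terms in (\ref{kin}) satisfy $\|Z^\alpha_t\|^2\le CLt$.

\begin{lm}\label{up}
For $\Psi$ as in Theorem \ref{kac}, and $1\le t\le L$,
$$\Bigl\|\int_0^t\Psi(s)\dd s\Bigr\|^2\le CL\,t^{3/2}\log(2t)\ .$$
\end{lm}

\pf Let $k(v,v')$ be the mean change of $\psi(v)+\psi(v')$ in a collision. For $\xi\in\R^3$ put $\Pi(\xi)=\xi\otimes\xi-\frac13|\xi|^2I$. A collision multiplies $\Pi(v-v')$ on average by $(3B_2-1)/2$; see \cite[Lemma 10.2]{CGL}. For the two choices of $\psi$, it follows that $k$ is $-\frac34(1-B_2)$ times the axial component of $\Pi(v-v')(v+v')$, or times the axial diagonal entry of $\Pi(v-v')$, respectively. A Gaussian integration gives
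$$\int k(v,v')\dd M(v')=-\beta\psi(v)\ ,\qquad\beta=\frac12(1-B_2)\quad\mbox{or}\quad\beta=\frac34(1-B_2)\ .$$

The points $y_i=(q_i,v_i)$ form a Poisson process of intensity $\mu=z\,\dd q\,\dd M$. For symmetric $F$, the double Poisson integral
$$I(F)=\sum_{i\ne j}F(y_i,y_j)-2\sum_i\int F(y_i,\cdot)\dd\mu+\iint F\,\dd\mu\,\dd\mu$$
satisfies $\|I(F)\|^2=2\|F\|^2_{L^2(\mu\otimes\mu)}$. Define
$$F_s(y,y')=1_{\{|q-q'+s(v-v')|\le1\}}\,k(v,v')\ .$$
If $g$ is the jump of $\Psi$, then $\E\overline{g^2}\le CL$ and
\begin{equation}\label{split}
\bar g=-\frac{4\pi}3z\beta\,\Psi+\frac12I(F_0)\ .
\end{equation}
By (\ref{fb}), it suffices to bound the time integral of $I(F_0)$.

For $2\le r\le L$, put
$$G=\int_0^r\Bigl(1-\frac sr\Bigr)F_s\,\dd s\ ,\qquad G'=\int_0^rF_s\,\dd s\ .$$
Free flight preserves $\mu$, so between collisions $I(G)$ has the time derivative $I(G')/r-I(F_0)$. If $g_1$ is the jump of $I(G)$, then
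\begin{equation}\label{ibp}
\int_0^tI(F_0)\dd s=\frac1r\int_0^tI(G')\dd s-I(G)\Big|_0^t+Z_t(g_1)\ .
\end{equation}

Both $|G|$ and $|G'|$ are at most $|k|\tau$, where $\tau$ is the time during $[0,r]$ that two free particles spend within distance one. We have $\int\tau\,\dd q'=4\pi r/3$ and $\tau\le\min\{r,\,2+4/|u-u'|\}$. Hence the squared norms of $G$ and $G'$ in $L^2(\mu\otimes\mu)$ are at most $CLr\log r$.

It remains to bound $g_1$. Adding two points $y,y'$ to the Poisson process changes $I(G)$ by $2G(y,y')$ plus twice the compensated sums of $G(y,\cdot)$ and $G(y',\cdot)$. A collision preserves $\mu\otimes\mu$. So the Mecke formula gives
$$\E\overline{g_1^2}\le C\iint_{|q-q'|\le1}\Bigl(G(y,y')^2+\|G(y,\cdot)\|^2_{L^2(\mu)}\Bigr)\dd\mu\,\dd\mu\le CLr\log r\ .$$
By (\ref{fb}), the squared norm of (\ref{ibp}) is at most $CL(t^2/r+tr)\log r$. Take $r=2\sqrt t$. \qed

\medskip

\noindent{\bf Proof of Theorem \ref{kac}:} The integral in the theorem equals $\|\int_0^t\Psi\,\dd s\|^2/(2tL)$, so the upper bound is Lemma \ref{up}.

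For the lower bound we may take $T$ dyadic. By (\ref{kin}), (\ref{fb}) and Lemma \ref{up}, hypothesis (\ref{hyp}) holds with $a=1/4$ and $K=C\log T$. Apply Lemma \ref{key} to the current whose kinetic part is a multiple of $\Psi$, with $a'=1/2$ and with $K'$ equal to $C$ times one plus the maximum in the theorem. We obtain
$$K'\,T^{-1}\bigl(CT\sqrt{\log T}\bigr)^{4/5}\ge T^{-5\delta}\ .$$
Thus $K'\ge T^{1/5-6\delta}$ for large $T$, and $\delta$ is arbitrary. \qed

\end{document}
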